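\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hyp}[theorem]{Hypothesis}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\im}{\operatorname{Im}}

\title[Noise-induced oscillations on the lattice]{Noise-induced oscillations for excitable systems with nearest-neighbour interaction, a renormalization approach}
\author{Claude}
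\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study excitable units on $\Z^d$, $d\ge3$, driven by independent noises and coupled to their nearest neighbours. For mean-field coupling, Lu\c con and Poquet showed that when the individual dynamics has a small speed $\delta$, the population follows a Gaussian average of the individual vector field, so that noise can create oscillations. We prove that this mechanism operates on the infinite lattice. If the averaged field has a stable limit cycle, the lattice follows it in synchrony, with one deterministic frequency, up to time $\exp(\delta^{-c})$. No symmetry or reversibility is assumed, and the FitzHugh--Nagumo model on $\Z^3$ is covered. The spectral gap of the mean-field theory is absent, and we replace it by a renormalization of the phase equation over $\delta^{-c}$ scales. For a class of rotation-invariant units we also obtain exactly periodic laws. This gives a nearest-neighbour system on $\Z^3$ which returns to rest without noise and oscillates for ever with noise.
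\end{abstract}

\maketitle

\section{Introduction}

\subsection{Lattice models of excitable units}
Let one unit evolve in $\R^q$ according to $\dot x=F(x)$. We have in mind excitable units, which sit at a stable rest state and answer a large enough kick by a long excursion. The standard example is the FitzHugh--Nagumo neuron
\begin{equation}\label{FHN}
F(v,w)=\Big(v-\frac{v^3}{3}-w,\ \frac1\tau(v+a-bw)\Big).
\end{equation}
We put one unit at each site of $\Z^d$ and consider
\begin{equation}\label{model}
\dd X_i=\Big(\delta F(X_i)-K\Big(X_i-\frac1{2d}\sum_{j\sim i}X_j\Big)\Big)\dd t+\sqrt2\,\sigma\dd B_i,\qquad i\in\Z^d .
\end{equation}
Here $K>0$, $\sigma$ is a $q\times q$ matrix, the $B_i$ are independent standard Brownian motions in $\R^q$, and $\delta>0$ is small. The question is whether noise and interaction can make the whole lattice oscillate although no unit oscillates by itself.

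\subsection{Oscillations induced by noise and interaction}
The answer is known to be positive when each unit is coupled to the average of the whole population. The first example is due to Scheutzow \cite{Sch}, and active rotators were treated in \cite{GPPP}. Lu\c con and Poquet \cite{LP1} studied the mean-field version of \eqref{model}. They proved that for small $\delta$ the law of a unit is nearly Gaussian, and that its mean follows $F$ averaged against this Gaussian. For \eqref{FHN} the averaged field can have a limit cycle when $F$ has none. They later treated coupling through the voltage alone \cite{LP2} and large finite populations \cite{LP3}. Numerical evidence for the phenomenon in a wide range of parameters is given in \cite{TPVE}.

\subsection{Local interactions}
Excitable media are usually coupled locally, and much less is known in that case. The limit theorems for diffusions on sparse graphs \cite{ORS,LRW} concern bounded time intervals. Time-periodic laws on lattices were constructed by Maes and Shlosman \cite{MS}, Jahnel and K\"ulske \cite{JKu}, and Jahnel and K\"oppl \cite{JKo}. These constructions start from a Gibbs measure with a broken continuous symmetry and make it rotate. The model \eqref{FHN} has no such structure, and its rotation has to be created by the noise.

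Grinstein, Mukamel, Seidin and Bennett \cite{GMSB} argued that the phase of an oscillating medium obeys the KPZ equation at large scales. They concluded that coherent oscillations can resist noise only when $d>2$. The KPZ equation at weak coupling in $d\ge3$ is well understood, see for instance \cite{MU}, but its analysis uses the Cole--Hopf transform, which is not available for \eqref{model}. Without noise, homogeneous oscillations are known to be stable under localized perturbations \cite{GS}. The noise in \eqref{model} acts at all sites and all times. We know of no earlier proof of noise-induced collective oscillations for nearest-neighbour diffusions on $\Z^d$.

Our main result, Theorem~\ref{th1}, shows that the criterion of \cite{LP1} holds on $\Z^d$ for every $d\ge3$, up to stretched exponential times. The only change is that the variance is multiplied by the Green function of the random walk. Theorem~\ref{th2} reaches all times for a symmetric class of units.

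\subsection{Slow-fast dynamics at every scale}
In the mean-field model all modes except the mean relax at a rate of order one, and a single slow-fast reduction suffices. On the lattice a modulation of the phase of wavelength $\ell$ relaxes in time $\ell^2$, so there are slow modes at all scales. Each scale shifts the frequency, and an error $\Delta\omega$ in the frequency destroys the approximation after a time $1/\Delta\omega$.

We therefore repeat the reduction. At each scale the smoothed phase solves a heat equation with a small random force, which is a holomorphic functional of the phase itself. When the scale is multiplied by $M$, the force is amplified by $M^2$. The amplification is compensated as follows.
\begin{itemize}
\item The random part is averaged over $M^{d+2}$ nearly independent cells and gains a factor $M^{-(d+2)/2}$. This is where $d\ge3$ is needed.
\item The constant part is absorbed in the frequency.
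\item The term linear in the gradient vanishes by reflection symmetry.
\item The dependence on the value of the phase averages out, because the phase rotates.
\item Three terms keep their size, among them the KPZ nonlinearity. We follow them explicitly.
\end{itemize}
Effective forces of this kind were introduced for stochastic PDEs by Kupiainen \cite{Ku} and developed by Duch \cite{Du}, in order to remove an ultraviolet cut-off. We use them at large scales, in the spirit of \cite{BK}. The change of variables in Section~\ref{sec:phase} combines Floquet coordinates with a device going back to Da Prato and Debussche \cite{DD}.

\subsection{Organisation of the paper}
The results are stated in Section~\ref{sec:results} and illustrated in Section~\ref{sec:examples}. Section~\ref{sec:apriori} contains the a priori estimates and the reduction to a phase and an amplitude. The effective equations are built in Section~\ref{sec:RG}. Theorems~\ref{th1} and~\ref{th2} are proved in Sections~\ref{sec:proof1} and~\ref{sec:proof2}.

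\section{Assumptions and main results}\label{sec:results}

\subsection{Notations}
Throughout, $d\ge3$. Let $P$ be the transition matrix of the simple random walk on $\Z^d$ and $G_d=\sum_{n\ge0}P^n(0,0)<\infty$. Set
\[
\Gamma=\frac{G_d}{K}\,\sigma\sigma^{T},\qquad \bar F(y)=\E F(y+N),\quad N\sim\mathcal N(0,\Gamma).
\]
The matrix $\Gamma$ is the equilibrium covariance at one site for \eqref{model} with $\delta=0$. Constants $c,C>0$ may depend on $d,F,K,\sigma$ and on the initial law. They never depend on $\delta$ or on the scale.

\subsection{Main assumptions}
We always assume that $F$ is locally Lipschitz, has polynomial growth and satisfies
\begin{equation}\label{onesided}
(F(x)-F(x'))\cdot(x-x')\le C|x-x'|^2 .
\end{equation}
Then \eqref{model} is well posed (Section~\ref{sec:wp}). For the main theorem we add the following.

\begin{hyp}\label{hyp}
\begin{enumerate}
\item $F$ is a polynomial.
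\item The equation $\dot y=\bar F(y)$ has a non-constant periodic solution $\gamma$ whose nontrivial Floquet multipliers lie in the open unit disc.
\item The $X_i(0)$ are i.i.d., bounded and independent of the noise. Their mean $y_0$ is in the basin of attraction of $\gamma$.
\end{enumerate}
\end{hyp}

The noise may be degenerate, and $X_i(0)=y_0$ is allowed. We write $y(t)$ for the solution of $\dot y=\bar F(y)$ with $y(0)=y_0$. There is a phase $\theta_0$ such that $|y(t)-\gamma(\theta_0+t)|\le Ce^{-ct}$.

\subsection{Synchronized oscillations}

\begin{theorem}\label{th1}
Under Hypothesis~\ref{hyp} there are $c,\delta_0>0$ with the following property. For $0<\delta\le\delta_0$ there exist a deterministic $\omega_\delta$ with $|\omega_\delta-1|\le\delta^c$, and a centred Gaussian field $U$, stationary in space and time, with one-site covariance $\Gamma+O(\delta^{1/2})$, such that with probability at least $1-\exp(-\delta^{-c})$,
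\begin{equation}\label{main}
\big|X_i(t/\delta)-U_i(t/\delta)-y(\omega_\delta t)\big|\le\delta^{c}
\end{equation}
for all $|i|\le\exp(\delta^{-c})$ and all $1\le t\le \exp(\delta^{-c})$.
\end{theorem}

By translation invariance, the law of every unit of the infinite lattice at time $t/\delta$ is within $O(\delta^c)$ of $\mathcal N(y(\omega_\delta t),\Gamma)$ in the bounded Lipschitz distance. So the population completes a stretched exponential number of cycles without losing amplitude or phase.

\begin{rem}
Theorem~\ref{th1} does not assert periodicity for all times, and for general $F$ we leave that question open. Heuristically, the noise displaces the field by an amount of order one in a region of size $\delta^{-1/2}$ at a cost of order $\delta^{1-d/2}$. A bound like \eqref{main}, uniform in space and time, should therefore fail beyond stretched exponential scales. Note also that $K$ is a scalar here, whereas \cite{LP1} allows a diagonal matrix. On a lattice, unequal coupling constants can destabilize the homogeneous oscillation.
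\end{rem}

\subsection{Exactly periodic solutions}

\begin{theorem}\label{th2}
Let $\sigma>0$ be a scalar and $F(x)=-\nabla\Psi(x)+\Omega x$. Assume that $\Omega$ is antisymmetric with $e^{2\pi\Omega}=I$, and that $\Psi$ is $C^2$, invariant under $e^{t\Omega}$ for all $t$, and satisfies $\Psi(x)\ge c|x|^2-C$. Suppose that no global minimizer of $\bar\Psi(y)=\E\Psi(y+N)$ lies in $\ker\Omega$.

Then for all small $\delta>0$ there is a translation invariant law $\nu$ on $(\R^q)^{\Z^d}$, with finite second moments and $\Omega\int x_0\dd\nu\ne0$, such that the solution of \eqref{model} started from $\nu$ has at time $t$ the law of $(e^{\delta t\Omega}x_i)_{i\in\Z^d}$ under $\nu$. In particular its law is periodic in time and not constant.
\end{theorem}

\section{Examples}\label{sec:examples}

\subsection{FitzHugh--Nagumo neurons}
Take \eqref{FHN} with $a=2/5$, $b=1$, and $\sigma=\mathrm{diag}(\sigma_1,\sigma_2)$, where $\sigma_2$ may vanish. The isolated neuron has a single equilibrium, with $v=-(6/5)^{1/3}<-1$, and it is stable. For large $\tau$ this is the classical excitable regime. As in \cite{LP1}, the averaged field is again of FitzHugh--Nagumo type:
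\[
\bar F(v,w)=\Big(uv-\frac{v^3}3-w,\ \frac1\tau(v+a-w)\Big),\qquad u=1-\frac{G_d\sigma_1^2}{K}.
\]
For $0<u<1$ it has a single equilibrium, which is on the middle branch of the cubic if and only if $a<\sqrt u\,(1-2u/3)$. This holds for $u\in[1/4,3/4]$. For large $\tau$, $\bar F$ then has an exponentially stable relaxation cycle \cite[Theorem 2.1]{KS}. The rest state of the isolated neuron is not on the middle branch, so for large $\tau$ it is attracted to this cycle.

Theorem~\ref{th1} thus applies when $1/4\le G_d\sigma_1^2/K\le3/4$, with every neuron initially at rest. Without noise nothing would move. With noise, the lattice $\Z^3$ fires in synchrony for a stretched exponential time.

\subsection{A unit with a globally attracting rest state}
Let $x=(z,w)\in\R^2\times\R$, let $\Omega$ generate the rotations of $z$, and set
\[
\Psi(z,w)=\tfrac12(|z|^2+w^2)+16\,(1-e^{-w^2/2})\,e^{-|z|^2/2}.
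\]
We have $w\,\partial_w\Psi\ge w^2$, and $z\cdot\nabla_z\Psi\ge|z|^2/2$ when $w$ is small. By the maximum principle, if $\sigma=0$ every solution of \eqref{model} with bounded initial data converges uniformly to $0$, for any $K\ge0$. If $G_d\sigma^2/K=1$, then up to a constant
\[
\bar\Psi(z,w)=\tfrac12(|z|^2+w^2)+8\,(1-2^{-1/2}e^{-w^2/4})\,e^{-|z|^2/4}.
\]
On the axis $z=0$ this is smallest at the origin. There its derivative in $|z|^2$ equals $\frac12-2(1-2^{-1/2})<0$. Hence no minimizer is on the axis, and Theorem~\ref{th2} gives an exactly periodic law which is due to the noise.

\section{Well-posedness and a priori estimates}\label{sec:apriori}

\subsection{Well-posedness and locality}\label{sec:wp}
Let $\delta\le1$. If two solutions have the same Brownian motion at site $i$, then by \eqref{onesided} their difference $D$ satisfies
\[
|D_i(t)|\le|D_i(0)|+C\int_0^t\big(|D_i|+(P|D|)_i\big)\dd s .
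\]
The process $X_i-\sqrt2\sigma B_i$ satisfies the same inequality, with an added polynomial in the Brownian motions of $i$ and its neighbours. Picard iteration on the paths of the neighbours therefore gives, when $\sup_i\E|X_i(0)|<\infty$, a unique solution with $\sup_i\E\sup_{s\le t}|X_i(s)|\le Ce^{Ct}$. The same holds on a torus, whose solutions we view as periodic solutions on $\Z^d$ with periodic noise. If two solutions share their Brownian motions within distance $\ell$ of $i$, then $\ell$ iterations give
\begin{equation}\label{local}
\E\sup_{s\le t}|D_i(s)|\le e^{Ct}\max_{|j-i|_1\le\ell}\E|D_j(0)|+Ce^{Ct}\frac{(Ct)^\ell}{\ell!}.
\end{equation}

\subsection{Slow variables and kernels}
From here to the end of Section~\ref{sec:proof1} we assume Hypothesis~\ref{hyp}, take $\delta$ small, and use slow variables. We put $\eps^2=2d\delta/K$ and write $X(t,x)$ for $X_{x/\eps}(t/\delta)$. Points are $z=(t,x)\in\R\times\eps\Z^d$, and the Brownian motions are two-sided. Then \eqref{model} reads
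\[
\cL X=F(X)+\xi,\qquad \cL=\partial_t-\Delta ,
\]
where $\Delta$ is the discrete Laplacian of $\eps\Z^d$, and the $\xi(\cdot,x)$ are independent white noises with covariance $2\delta^{-1}\sigma\sigma^T$.

Integrals, convolutions and the norm $\|\cdot\|_1$ refer to the measure $\dd t\,\eps^d\sum_x$. We set $|z|=\max(|t|^{1/2},|x|_\infty)$ and define the past box
\[
B_\ell(z)=\{z':\ t'\le t,\ |z-z'|\le\ell\}.
\]
The symbol $\nabla$ denotes the collection of the $2d$ difference quotients at a site, and $\bar\partial_i$ is the centred difference quotient. We write $D^\alpha=\partial_t^{\alpha_0}\partial_1^{\alpha_1}\cdots\partial_d^{\alpha_d}$, with forward difference quotients in space and weight $|\alpha|=2\alpha_0+\alpha_1+\dots+\alpha_d$. A \emph{lattice symmetry} is a permutation of the coordinates of $x$ composed with sign changes.

Let $p$ be the heat kernel of $\cL$, and $p_t=p(t,\cdot)$. We use the standard bounds (see for instance \cite[Section 5]{HM})
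\[
|D^\alpha p(z)|\le C_\alpha(|z|+\eps)^{-d-|\alpha|},\qquad \eps^d\sum_x|\nabla p_t(x)|\le Ct^{-1/2}\qquad(t>0).
\]
Fix a smooth cut-off $\zeta$, invariant under lattice symmetries, equal to $1$ for $|z|\le1/4$ and to $0$ for $|z|\ge1/2$. For $\ell\ge1$ define
\[
H^\ell(z)=p(z)\,\zeta(t/\ell^2,x/\ell),\qquad \cL H^\ell=\boldsymbol\delta_0-k^\ell ,
\]
where $\boldsymbol\delta_0$ is the unit for convolution. Both kernels are symmetric and supported in $\{t\ge0,\ |z|\le\ell\}$. The kernel $k^\ell$ vanishes for $|z|\le\ell/5$. Since $p(\cdot,x)$ vanishes at $t=0$ to order $|x|_1/\eps$, the kernel $k^\ell$ has any fixed number of derivatives when $\eps$ is small. Moreover
\begin{equation}\label{kernels}
\int k^\ell=1,\quad |D^\alpha k^\ell|\le C_\alpha\ell^{-d-2-|\alpha|},\quad \|H^\ell\|_1\le C\ell^2,\quad\|\nabla H^\ell\|_1\le C\ell .
\end{equation}
We write $H=H^1$ and $k=k^1$.

\subsection{Gaussian estimates}
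Let $U=H*\xi$ and $Y=X-U$, so that $\cL Y=F(U+Y)+k*\xi$. Let $D_F\geq1$ bound the degree of $F$. For multi-indices $\nu$ with $1\le|\nu|\le D_F$ put
\[
c_\nu=\partial^\nu F/\nu!,\qquad \Xi_\nu=U^\nu-\E N^\nu,\qquad Z_\nu=H*\Xi_\nu .
\]
Then
\begin{equation}\label{Yeq}
\cL Y=\bar F(Y)+\sum_\nu c_\nu(Y)\Xi_\nu+k*\xi,\qquad \cL Z_\nu=\Xi_\nu-k*\Xi_\nu .
\end{equation}
We call a point $z$ \emph{regular} if, at $z$ and for all $\nu$,
\[
|U|\le\eps^{-1/(50D_F)},\qquad |Z_\nu|+|\nabla Z_\nu|+|k*\Xi_\nu|+|k*\xi|\le\eps^{1/5}.
\]
All these fields depend only on the noise in $B_3(z)$. Put $t_1=\eps^{1/3}$ and $V=p_{t_1}*Y(0)-y_0$, the convolution being in space. We call a site $x$ \emph{well prepared} if $|V(x)|+|\nabla V(x)|\le\eps^{1/5}$.

\begin{lemma}\label{lem:gauss}
The covariance of $U(z)$ is $\Gamma+O(\eps)$. There is $c_0>0$ such that for each $x$, with probability at least $1-\exp(-\eps^{-c_0})$, the site $x$ is well prepared and all points of $[0,1]\times\{x\}$ are regular. This also holds on tori of side at least $10$ in slow units.
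\end{lemma}

\begin{proof}
We have
\[
\mathrm{Cov}(U(z),U(z'))=2\delta^{-1}\eps^d\sigma\sigma^T\int H(z-z'')H(z'-z'')\dd z''.
\]
With $p$ in place of $H$ and $z=z'$, the right side equals $\Gamma$. Since $\int_{|z|\ge1/4}p^2\le C$ for $d\ge3$, the error is $O(\eps^{d-2})$. The bounds on $p$ also give $|\mathrm{Cov}(U(z),U(z'))|\le C(1+|z-z'|/\eps)^{-1}$. By Wick's formula the same bound holds for $\Xi_\nu$, and $\E\Xi_\nu=O(\eps)$.

Each kernel $h\in\{H,\nabla H,k\}$ is bounded by $C(|z|+\eps)^{-d-1}$ and supported in $|z|\le2$. Bounding the covariance by $C\eps^{1/2}(|z-z'|+\eps)^{-1/2}$, we get $\E|h*\Xi_\nu|^2\le C\eps^{1/2}$. Also $\E|k*\xi|^2\le C\eps^{d-2}$. These variables are polynomials of bounded degree in Gaussian variables. By hypercontractivity \cite[Theorem 6.7]{Ja}, each exceeds a fixed multiple of $\eps^{1/5}$ with probability at most $\exp(-\eps^{-c})$.

The time increments of $U$ and of $k*\xi$ have variance at most $C\eps^{-2}|t-t'|$ and $C\eps|t-t'|$ respectively. The usual bound on Gaussian suprema handles these two fields on $[0,1]$. When the bound on $U$ holds in a neighbourhood, the fields $h*\Xi_\nu$ are $\eps^{-C}$-Lipschitz in time. A union bound over a time grid of mesh $\eps^{C+1}$ handles them.

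Finally, $p_{t_1}*U(0)$ and its gradient are Gaussian with variance at most $C\eps t_1^{-3/2}=C\eps^{1/2}$. The contribution of $X(0)-y_0$ to $V$ and $\nabla V$ is a sum of independent bounded centred variables with an even smaller variance proxy, and Hoeffding's inequality applies.
\end{proof}

\subsection{Phase and amplitude}\label{sec:phase}
Let $\chi$ be a real analytic local diffeomorphism of $\R^q$. Define a new unknown $u$ by
\[
Y=\cX(u,Z):=\chi(u)+\sum_\nu c_\nu(\chi(u))Z_\nu .
\]
With $w=(u,Z)$, the discrete chain rule is $\cL\cX(w)=D\cX(w)\cL w-\mathcal Q$, where
\[
\mathcal Q=\sum_{e}\int_0^1(1-s)\,D^2\cX(w+s\eps\nabla_ew)[\nabla_ew,\nabla_ew]\dd s
\]
and $e$ runs over the $2d$ unit vectors. So \eqref{Yeq} becomes
\begin{equation}\label{change}
\partial_u\cX\,\cL u=\bar F(\cX)+\sum_\nu\big[c_\nu(\cX)-c_\nu(\chi)\big]\Xi_\nu+\sum_\nu c_\nu(\chi)\,k*\Xi_\nu+k*\xi+\mathcal Q .
\end{equation}
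At a regular point, each $\Xi_\nu=O(\eps^{-1/50})$ is now multiplied by a factor $O(\eps^{1/5})$.

\begin{lemma}\label{lem:transient}
There is $C_0$ such that the following holds on a torus. Suppose that all sites are well prepared, that all points with $0\le t\le t_0$ are regular, and that $C_0e^{C_0t_0}\eps^{1/7}\le1$. Then
\[
|Y-y(t)|+|\nabla Y|\le C_0e^{C_0t}\eps^{1/7}\qquad\text{for }t_1\le t\le t_0 .
\]
\end{lemma}

\begin{proof}
By the maximum principle, on $[0,t_1]$ we have $|Y|\le C\eps^{-1/(50D_F)}$ and $|\cL Y|\le C\eps^{-1/50}$. Duhamel's formula then gives
\[
|Y(t_1)-y_0|+|\nabla Y(t_1)|\le\eps^{1/5}+Ct_1^{1/2}\eps^{-1/50}\le\eps^{1/7}.
\]
For later times use \eqref{change} with $\chi$ the identity. In this case every term of $\mathcal Q$ contains a factor $Z$ or $\nabla Z$. So $\cL u=\bar F(u)+O(\eps^{1/7})$ as long as $|u-y(t)|+|\nabla u|\le2$. Duhamel's formula and Gr\"onwall's lemma with the kernel $1+t^{-1/2}$ conclude the proof.
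\end{proof}

Near the cycle we choose another $\chi$. Let $T_\gamma$ be twice the period of $\gamma$. Floquet theory provides a real matrix $A$, whose eigenvalues have negative real parts, and a real analytic $T_\gamma$-periodic $q\times(q-1)$ matrix $Q$, such that $(\gamma',Q)$ is invertible and $Q'+QA=D\bar F(\gamma)Q$. For $u=(\psi,a)\in\R\times\R^{q-1}$ put
\[
\chi(u)=\gamma(\psi)+Q(\psi)a .
\]
Then $D\chi^{-1}\bar F(\chi)=(1,Aa)+O(|a|^2)$. At regular points, \eqref{change} takes the form
\begin{equation}\label{phaseamp}
\cL\psi=1+\cN^\psi(u),\qquad(\cL-A)a=\cN^a(u).
\end{equation}
Here $\cN=(\cN^\psi,\cN^a)$ at $z$ is a function of $u(z)$, $\nabla u(z)$ and the noise in $B_3(z)$. We define it to be $0$ at points which are not regular. It is $T_\gamma$-periodic in $\psi$, real for real arguments, and covariant under translations and lattice symmetries. For some $s\in(0,1)$ independent of $\delta$, it is holomorphic for $|\im\psi|,|a|,|\nabla u|<s$, and there
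\begin{equation}\label{Nbound}
|\cN(u)|\le C\big(|a|^2+|\nabla u|^2+\eps^{1/7}\big).
\end{equation}

\section{Effective equations for the phase}\label{sec:RG}

\subsection{Parameters and effective forces}
Let $M=\eps^{-c_1}$ and $t_0=C_1\log M$. We first fix $C_1$ large and then $c_1\in(0,c_0)$ small, so that for small $\delta$
\begin{equation}\label{choice}
|y(t)-\gamma(\theta_0+t)|\le M^{-14}\ \text{ for }t\ge t_0/2,\qquad C_0e^{C_0t_0}\eps^{1/7}\le M^{-20}.
\end{equation}
The other parameters are
\begin{gather*}
r=M^{-10},\qquad\beta=M^{-17},\qquad\eta=M^{-6},\qquad R=M^{1/(4(d+2))},\\
J=\lfloor R/10\rfloor,\qquad n_*=\lfloor R^{1/2}\rfloor,\qquad m=16(d+2)+4 .
\end{gather*}
Note that $\eta r=M\beta$ and $M^{-J}\le e^{-R}$. The scales are $\ell_n=M^{n+1}$ for $n\ge0$. We put
\[
k_n=k^{\ell_n},\qquad \hat H_n=H^{\ell_n}+k_n*H^{\ell_n},\qquad s_n=s/2-nMr .
\]
Since $\cL\hat H_n=\boldsymbol\delta_0-k_n*k_n$, every function $w$ that is $C^1$ in time satisfies
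\begin{equation}\label{split}
w=k_n*k_n*w+\hat H_n*\cL w .
\end{equation}
For a complex function $w$ on $B_{R\ell_n}(z)$ of class $C^{m/2}$ in time, let
\[
[w]_{n,z}=\max_{1\le|\alpha|\le m}\ell_n^{|\alpha|}\sup_{B_{R\ell_n}(z)}|D^\alpha w|,\qquad\|w\|_{n,z}=\max\big(|w(z)|,[w]_{n,z}\big).
\]
The supremum is over the differences that involve only points of the box. Given a real frequency $\omega_n$, define
\[
\cD_n(z)=\{\psi:\ |\im\psi(z)|<s_n,\ [\psi-\omega_nt]_{n,z}<r\}.
\]

\begin{definition}\label{def:force}
A \emph{force at scale $n$}, with frequency $\omega_n\in[1/2,2]$, is a random functional $f_n[\psi]=k_n*\Pi_n[\psi]+g_n[\psi]$ with the following properties.
\begin{enumerate}
\item There are real constants with $|\lambda_n^1|+|\lambda_n^2|+r|\lambda_n^3|\le C_*nR\beta/r$ such that
\[
\Pi_n[\psi]=\lambda_n^1(\partial_t\psi-\omega_n)+\lambda_n^2\Delta\psi+\lambda_n^3\sum_i(\bar\partial_i\psi)^2 .
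\]
\item $g_n[\psi](z)$ is a measurable function of the restrictions of $\psi$ and of the noise to $B_{R\ell_n}(z)$. It is covariant under space-time translations and lattice symmetries acting on both. It is real for real $\psi$ and unchanged by $\psi\mapsto\psi+T_\gamma$.
\item For every value of the noise, $\psi\mapsto g_n[\psi](z)$ is holomorphic on $\cD_n(z)$ and bounded there by $\beta\ell_n^{-2}$.
\end{enumerate}
\end{definition}

The constant $C_*$ depends only on $d$ and is fixed in the proof of Proposition~\ref{prop:step}. For $n\le n_*$ the definition implies
\begin{equation}\label{fbound}
|f_n[\psi](z)|\le\eta r\ell_n^{-2}\qquad\text{on }\cD_n(z).
\end{equation}
Let $\cD_n'(z)$ be the convex set where $|\im\psi(z)|\le s_n-r/2$ and $[\psi-\omega_nt]_{n,z}\le r/2$. By Cauchy's estimates, for the norm $\|\cdot\|_{n,z}$,
\begin{equation}\label{Lip}
\mathrm{Lip}(f_n)\le2\eta\,\ell_n^{-2},\qquad\mathrm{Lip}(g_n)\le2\beta r^{-1}\ell_n^{-2}\qquad\text{on }\cD'_n(z).
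\end{equation}

\subsection{The first scale}
Set $\omega_0=1$ and $\Pi_0=0$. For $\psi_0\in\cD_0(z)$, consider the map on fields $u=(\psi,a)$ given by
\[
\mathcal S(u)=\Big(\psi_0+\hat H_0*\cN^\psi(u),\ \ (e^{tA}H^{M})*\cN^a(u)+(e^{tA}k_0)*a\Big).
\]
We use the norm $\sup(|u|+|\nabla u|)$ and the ball $\mathcal B$ of radius $r$ around $u^{(0)}=(\psi_0,0)$. If $u$ is given on $B_\rho(z)$ with $\rho\le RM$, then $\mathcal S(u)$ is defined on $B_{\rho-4M}(z)$. In this sense we have the following.

\begin{lemma}\label{lem:first}
The map $\mathcal S$ preserves $\mathcal B$ and is $M^{-1}$-Lipschitz on it. The functional
\[
f_0[\psi_0]=g_0[\psi_0]=k_0*\cN^\psi(\mathcal S^Ju^{(0)})
\]
is a force at scale $0$.
\end{lemma}

\begin{proof}
On $B_{RM}(z)$ we have $|\im\psi_0|\le s/2+CR^2r$ and $|\nabla\psi_0|\le Cr/M$. By \eqref{Nbound} and \eqref{choice}, $|\cN|\le Cr^2$ on the ball of radius $2r$. By Cauchy's estimates, $\cN$ is $Cr$-Lipschitz on $\mathcal B$. The kernels $\hat H_0$, $e^{tA}H^M$ and their gradients have $L^1$ norm at most $CM^2$. By \eqref{kernels} and the decay of $e^{tA}$, we have $\|e^{tA}k_0\|_1\le CM^{-2}$.

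Hence $\mathcal S$ maps $\mathcal B$ into the ball of radius $CM^2r^2+CM^{-2}r\le r$, with Lipschitz constant $CM^2r+CM^{-2}\le M^{-1}$. Finally $|g_0|\le Cr^2\le\beta\ell_0^{-2}$. Locality holds because $4(J+1)\le R$. Covariance, periodicity and holomorphy are inherited from $\cN$.
\end{proof}

\subsection{From one scale to the next}
The step rests on \eqref{split}. Suppose that $\cL\psi_n=\omega_n+k_n*f_n[\psi_n]$. Fix a constant $v_n$, put $\omega_{n+1}=\omega_n+v_n$, and let $\varphi=f_n[\psi_n]-v_n$. Then $\psi=\psi_n-\hat H_{n+1}*k_n*\varphi$ solves
\[
\cL\psi=\omega_{n+1}+k_{n+1}*(k_{n+1}*k_n*\varphi),
\]
and $\varphi$ is a fixed point of
\[
\cT_\psi\varphi=f_n\big[\psi+\hat H_{n+1}*k_n*\varphi\big]-v_n .
\]
We replace the fixed point by $J$ iterations, in order to keep a finite range of dependence. If $\psi\in\cD_{n+1}(z)$ and $\varphi$ is given on $B_\rho(z)$ with $\rho\le R\ell_{n+1}$, we regard $\cT_\psi\varphi$ as a function on $B_{\rho-4\ell_{n+1}}(z)$.

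\begin{proposition}\label{prop:step}
Let $f_n$ be a force at scale $n<n_*$, with $|\omega_n-1|\le1/4$. There are a real number $v_n$ with $|v_n|\le\beta\ell_n^{-2}$, a force $f_{n+1}$ at scale $n+1$ with frequency $\omega_{n+1}=\omega_n+v_n$, and events $\cE_{n+1}(z)$ depending only on the noise in $B_{R\ell_{n+1}}(z)$, such that:
\begin{enumerate}
\item for $\psi\in\cD_{n+1}(z)$, the map $\cT_\psi$ preserves the set $\{|\varphi|\le3\eta r\ell_n^{-2}\}$ and is $M^{-1}$-Lipschitz on it for the supremum norm;
\item on $\cE_{n+1}(z)$, for all $\psi\in\cD_{n+1}(z)$,
\[
f_{n+1}[\psi](z)=\big(k_{n+1}*k_n*\cT_\psi^J0\big)(z);
\]
\item for each $z$, with probability at least $1-\exp(-M^{1/2})$, the event $\cE_{n+1}(z+(t,0))$ occurs for all $t\in[0,1]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\ell=\ell_{n+1}=M\ell_n$, $\kappa=k_{n+1}*k_n$ and $\bar g[\psi]=\E g_n[\psi]$. The functional $\bar g$ is deterministic, holomorphic, covariant, periodic, and bounded by $\beta\ell_n^{-2}$. Let $\phi_\theta(t,x)=\theta+\omega_nt$. At the origin define, for $|\im\theta|<s_n$,
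\begin{align*}
\mu_0(\theta)&=\bar g[\phi_\theta],&\mu_1(\theta)&=D\bar g[\phi_\theta](t),\\
\mu_2(\theta)&=D\bar g[\phi_\theta](x_1^2/2),&\mu_3(\theta)&=\tfrac12D^2\bar g[\phi_\theta](x_1,x_1).
\end{align*}
These functions are holomorphic, $T_\gamma$-periodic and real on $\R$. We have $[t]_{n,0}=\ell_n^2$, $[x_1^2/2]_{n,0}\le CR\ell_n^2$ and $[x_1]_{n,0}=\ell_n$. Cauchy's estimates give
\begin{equation}\label{mubounds}
|\mu_0|\le\beta\ell_n^{-2},\qquad|\mu_1|+|\mu_2|+r|\mu_3|\le C_*R\beta/r ,
\end{equation}
and this fixes $C_*$. Let $\bar\mu_j$ be the mean of $\mu_j$ over a real period. We set
\[
v_n=\bar\mu_0,\qquad\lambda_{n+1}^j=\lambda_n^j+\bar\mu_j\quad(j=1,2,3).
\]
Then item (1) of Definition~\ref{def:force} holds at scale $n+1$.

Fix $\psi\in\cD_{n+1}(z)$. We write $\approx$ for equality at $z$ up to $CM^{-1/2}\beta\ell^{-2}$, uniformly in $\psi$ and in the noise.

\smallskip
\emph{Step 1: the iteration.} Since $|v_n|\le r\ell^{-2}$, we have $|\partial_t\psi-\omega_n|\le2r\ell^{-2}$. So, whenever $B_{R\ell_n}(z')\subset B_{R\ell}(z)$,
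\begin{equation}\label{inside}
[\psi-\omega_nt]_{n,z'}\le r/M,\qquad|\im\psi(z')|\le s_{n+1}+CR^2r\le s_n-r .
\end{equation}
Putting the derivatives on $k_n$, we also get
\[
\|\hat H_{n+1}*k_n*\varphi\|_{n,z'}\le C\ell^2\sup|\varphi| .
\]
If $|\varphi|\le3\eta r\ell_n^{-2}$, this is at most $CM^2\eta r\le r/4$, so the argument of $f_n$ in $\cT_\psi\varphi$ lies in $\cD'_n(z')$. By \eqref{fbound}, $|\cT_\psi\varphi|\le2\eta r\ell_n^{-2}$. By \eqref{Lip}, $\cT_\psi$ has Lipschitz constant $CM^2\eta\le M^{-1}$. This proves (1). It also gives
\[
|\cT^J_\psi0-\cT_\psi0|\le CM^2\eta^2r\ell_n^{-2}=CM^{-1}\beta\ell^{-2}.
\]
Since $\cT_\psi0=f_n[\psi]-v_n$, we obtain
\begin{equation}\label{decomp}
\kappa*\cT_\psi^J0\approx\kappa*k_n*\Pi_n[\psi]+\big(\kappa*\bar g[\psi]-v_n\big)+\kappa*(g_n-\bar g)[\psi].
\end{equation}

\smallskip
\emph{Step 2: expansion of the mean.} Let $z'$ be in the support of $\kappa(z-\cdot)$, and take $z'$ as origin. On $B_{R\ell_n}(z')$ write $\psi=\phi_{\psi(z')}+w_1+w_2+w_3$, with
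\begin{align*}
w_1&=\sum_ix_i\,\bar\partial_i\psi(z'),\\
w_2&=t\,(\partial_t\psi(z')-\omega_n)+\tfrac12\sum_ix_i^2\,\Delta_i\psi(z')+\sum_{i<j}x_ix_j\,\partial_i\partial_j\psi(z').
\end{align*}
Here $\Delta_i$ is the centred second difference quotient. The three functions $w_j$ vanish at $z'$. Taylor's formula in time and Newton's formula in space give
\[
[w_1]_{n,z'}\le Cr/M,\qquad[w_2]_{n,z'}\le CRr/M^2,\qquad[w_3]_{n,z'}\le CR^2r/M^3 .
\]
The map $w\mapsto\bar g[\phi_{\psi(z')}+w](z')$ is holomorphic and bounded by $\beta\ell_n^{-2}$ on $\{w(z')=0,\ [w]_{n,z'}<r\}$. Hence
\[
\bar g[\psi](z')=\mu_0(\psi(z'))+D\bar g(w_1)+D\bar g(w_2)+\tfrac12D^2\bar g(w_1,w_1)+O\big(R^2M^{-3}\beta\ell_n^{-2}\big),
\]
with derivatives taken at $\phi_{\psi(z')}$. This point is invariant under lattice symmetries. So $D\bar g$ vanishes on $x_i$, and on $x_ix_j$ for $i\neq j$. It takes the same value on all the $x_i^2$, and $D^2\bar g(x_i,x_j)$ is a multiple of the identity matrix. Put
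\[
A_0=1,\qquad A_1=\partial_t\psi-\omega_n,\qquad A_2=\Delta\psi,\qquad A_3=\sum_i(\bar\partial_i\psi)^2 .
\]
Since $R^2M^{-3}\ell_n^{-2}=R^2M^{-1}\ell^{-2}$, we have shown that
\[
\kappa*\bar g[\psi]\approx\sum_{j=0}^3\kappa*\big(\mu_j(\psi)A_j\big).
\]

\smallskip
\emph{Step 3: averaging over the rotation.} Let $\Phi_j$ be the primitive of $\mu_j-\bar\mu_j$ vanishing at $0$. It is periodic on the strip, so $|\Phi_j|\le C\sup|\mu_j|$. We have
\[
\omega_n\big(\mu_j(\psi)-\bar\mu_j\big)=\partial_t\big[\Phi_j(\psi)\big]-\big(\mu_j(\psi)-\bar\mu_j\big)A_1 .
\]
Multiply by $A_j$, convolve with $\kappa$, and integrate the first term by parts in time. We have $\|\partial_t\kappa\|_1\le C\ell^{-2}$ and $|A_1|\le\ell^{-2}$. By \eqref{mubounds},
\[
\sup|\mu_j|\,\big(|A_j|+\ell^2|\partial_tA_j|\big)\le C\beta\ell_n^{-2}.
\]
Therefore
\[
\big|\kappa*\big((\mu_j(\psi)-\bar\mu_j)A_j\big)(z)\big|\le C\beta\ell_n^{-2}\ell^{-2}\le CM^{-2}\beta\ell^{-2}.
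\]
So each $\mu_j(\psi)$ may be replaced by $\bar\mu_j$, and the term $j=0$ cancels $v_n$ in \eqref{decomp}.

The remaining terms are $\kappa*k_n*\Pi_n[\psi]$ and $\kappa*\sum_{j\ge1}\bar\mu_jA_j$. Both $\Pi_n[\psi]$ and $\sum_{j\ge1}\bar\mu_jA_j$ are bounded by $C(n+1)R\beta\ell^{-2}$. The kernels $\kappa$ and $\kappa*k_n$ are within $C/M$ of $k_{n+1}$ in $L^1$. Moreover
\[
\sum_{j\ge1}\lambda^j_{n+1}A_j=\Pi_{n+1}[\psi]+\lambda^1_{n+1}v_n,\qquad|\lambda_{n+1}^1v_n|\le M^{-1}\beta\ell^{-2}.
\]
Since $(n+1)R\le M^{1/2}$, relation \eqref{decomp} becomes
\begin{equation}\label{reduced}
\kappa*\cT_\psi^J0-k_{n+1}*\Pi_{n+1}[\psi]\approx W[\psi](z),\qquad W[\psi]:=\kappa*(g_n-\bar g)[\psi].
\end{equation}
We define
\begin{align*}
\cE_{n+1}(z)&=\Big\{\sup_{\psi\in\cD_{n+1}(z)}|W[\psi](z)|\le\tfrac12\beta\ell^{-2}\Big\},\\
g_{n+1}[\psi](z)&=\mathbf 1_{\cE_{n+1}(z)}\,\big(\kappa*\cT_\psi^J0-k_{n+1}*\Pi_{n+1}[\psi]\big)(z).
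\end{align*}
By \eqref{reduced}, $|g_{n+1}|\le\beta\ell^{-2}$. The event does not depend on $\psi$, so $g_{n+1}$ is holomorphic, being built from bounded holomorphic maps by composition and integration. Locality holds because $4J+3\le R$. Covariance, reality and periodicity are preserved by every operation used. Thus $f_{n+1}$ is a force, and (2) holds.

\smallskip
\emph{Step 4: the random part.} It remains to prove (3). First fix $\psi$. Cut the support of $\kappa(z-\cdot)$ into at most $C(M/R)^{d+2}$ parabolic cells of size $R\ell_n$. Each cell contributes to $W[\psi](z)$ a centred variable bounded by $C(R/M)^{d+2}\beta\ell_n^{-2}$. By locality of $g_n$, the cells can be sorted into a bounded number of classes within which these variables are independent. Hoeffding's inequality gives, since $d\ge3$,
\begin{equation}\label{hoeff}
\Pb\big(|W[\psi](z)|>\tfrac14\beta\ell^{-2}\big)\le C\exp\big(-cM^{d-2}R^{-d-2}\big)\le C\exp(-cM^{3/4}).
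\end{equation}

Let $\mathcal C$ be the set of restrictions to $B_{4\ell}(z)$ of the elements of $\cD_{n+1}(z+(t,0))$, $t\in[0,1]$. By periodicity we may assume that $\operatorname{Re}\psi(z)\in[0,T_\gamma]$. Cover $B_{4\ell}(z)$ by $CR^{d+2}=CM^{1/4}$ cells of size $\ell/R$, and choose a point in each. Sort the functions of $\mathcal C$ according to the values of $\ell^{|\alpha|}D^\alpha\psi$, $|\alpha|\le m-2$, at these points, rounded to precision $rM^{-4}$. There are at most $\exp(CM^{1/4}\log M)$ classes.

Let $w$ be the difference of two functions in the same class. For $|\alpha|\le3$, Taylor's formula gives
\[
\ell^{|\alpha|}|D^\alpha w|\le Cr\big(M^{-4}+R^{-(m-4)}\big)\le CrM^{-4}.
\]
For $4\le|\alpha|\le m$ we have directly $\ell_n^{|\alpha|}|D^\alpha w|\le2rM^{-4}$. Hence $\|w\|_{n,z'}\le CrM^{-4}$ for $z'$ in the support of $\kappa(z-\cdot)$. The bounds \eqref{inside} hold on $\mathcal C$, so by \eqref{Lip} the value $W[\psi](z)$ varies by at most $CM^{-2}\beta\ell^{-2}$ within a class.

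Finally, shifting $z$ by a time $t\in[0,1]$ changes the kernel by at most $C\ell^{-2}\le CM^{-4}$ in $L^1$. It therefore changes $W[\psi]$ by at most $CM^{-2}\beta\ell^{-2}$. Applying \eqref{hoeff} to one representative of each class, we see that the event in (3) fails with probability at most
\[
C\exp\big(CM^{1/4}\log M-cM^{3/4}\big)\le\exp(-M^{1/2}).\qedhere
\]
\end{proof}

Starting from Lemma~\ref{lem:first}, we obtain forces $f_0,\dots,f_{n_*}$. We set $\omega_\delta=\omega_{n_*}$. Summing the bounds on the $v_j$ gives
\begin{equation}\label{omega}
|\omega_\delta-\omega_n|\le2\beta\ell_n^{-2}\qquad(0\le n\le n_*).
\end{equation}
The same sum shows that the condition $|\omega_n-1|\le1/4$ holds at every step.

\section{Proof of Theorem \ref{th1}}\label{sec:proof1}

\subsection{The good event}
Let $T_{-1}=t_0$ and $T_n=T_{n-1}+2R^2\ell_n^2$, and put $T=T_{n_*+1}$. For small $\delta$ we have $M^{2n_*}\le T$ and $T/\delta\le M^{3n_*}$.

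We first work on the torus with $L=\lceil M^{10n_*}\rceil$ sites per side. It is much larger than all the boxes used in Section~\ref{sec:RG}, so the forces and events defined there make sense on it and have the same probabilities. Let $\mathcal G$ be the event that all sites are well prepared, that all points with $0\le t\le T$ are regular, and that $\cE_n(z)$ occurs at all these points for $1\le n\le n_*$.

The logarithm of $n_*TL^d$ is $O(R^{1/2}\log M)$, and $M\le\eps^{-c_0}$. Lemma~\ref{lem:gauss} and Proposition~\ref{prop:step}(3) therefore give
\[
\Pb(\mathcal G)\ge1-\exp(-M^{1/3}).
\]
The rest of the argument on the torus is deterministic and takes place on $\mathcal G$.

By Lemma~\ref{lem:transient} and \eqref{choice}, at time $t_0$ we can write $Y=\cX(u,Z)$ with $u=(\psi,a)$ close to $(\theta_0+t_0,0)$ at all sites. Put
\[
\Theta(t)=\sup_x|\psi-\theta_0-\omega_\delta t|,\qquad\Lambda(t)=\Theta(t)+\sup_x\big(|a|+|\nabla u|\big).
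\]
Using also \eqref{omega}, we have $\Lambda(t_0)\le rM^{-3}$. Let $\tau$ be the first time after $t_0$ at which $\Lambda=r/M$, or $\tau=T$ if there is none before $T$. On $[t_0,\tau]$ the field $u$ is well defined, solves \eqref{phaseamp}, and $|\cN(u)|\le Cr^2$. We show that $\Lambda(\tau)<r/M$.

\subsection{The solution satisfies the effective equations}
Define the smoothed phases and their actual forces by
\begin{align*}
\psi_0&=t+k_0*k_0*(\psi-t),&\varphi_0&=k_0*\cN^\psi(u),\\
\psi_{n+1}&=\omega_{n+1}t+k_{n+1}*k_{n+1}*(\psi_n-\omega_{n+1}t),&\varphi_{n+1}&=k_{n+1}*k_n*(\varphi_n-v_n).
\end{align*}
By \eqref{phaseamp} and \eqref{split},
\begin{gather}
\cL\psi_n=\omega_n+k_n*\varphi_n,\label{exact1}\\
\psi-\psi_0=\hat H_0*\cN^\psi(u),\qquad\psi_n-\psi_{n+1}=\hat H_{n+1}*k_n*(\varphi_n-v_n).\label{exact2}
\end{gather}

\begin{lemma}\label{lem:follow}
For $0\le n\le n_*$ and all $z$ with $T_n-\ell_n^2\le t\le\tau$, we have $\psi_n\in\cD_n(z)$ and
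\begin{equation}\label{follow}
|\psi_n-\psi|\le C(n+1)M^2\eta r,\qquad|\varphi_n-f_n[\psi_n]|\le C^{n+1}e^{-R}.
\end{equation}
In particular $|\varphi_n|\le2\eta r\ell_n^{-2}$ there.
\end{lemma}

\begin{proof}
The last claim follows from \eqref{follow} and \eqref{fbound}, because $n\le R^{1/2}$ implies $C^{n+1}e^{-R}\le\eta r\ell_n^{-2}$. We argue by induction. The choice of $T_n$ ensures that all boxes used at level $n$ lie after time $T_{n-1}$.

Let $n=0$. Putting the derivatives on the kernels and using \eqref{omega},
\[
[\psi_0-t]_{0,z}\le Cr/M+2\beta<r,
\]
so $\psi_0\in\cD_0(z)$. By \eqref{exact2}, $\psi-\psi_0$ and its gradient are $O(M^2r^2)$. This gives the first bound in \eqref{follow} and shows that $u\in\mathcal B$. Since $(\cL-A)(e^{tA}H^M)=\boldsymbol\delta_0-e^{tA}k_0$, equations \eqref{phaseamp} and \eqref{exact2} say that $\mathcal S(u)=u$. By Lemma~\ref{lem:first}, $u$ is within $rM^{-J}$ of $\mathcal S^Ju^{(0)}$. This gives the second bound.

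Assume the lemma at level $n$, and put $\varphi=\varphi_n-v_n$. Then $|\varphi|\le3\eta r\ell_n^{-2}$, so by \eqref{exact2}
\begin{equation}\label{jump}
|\psi_{n+1}-\psi_n|\le CM^2\eta r .
\end{equation}
This gives the first bound in \eqref{follow}. Next, $|\psi_n-\theta_0-\omega_\delta t|\le2r/M$ after time $T_n$. The definition of $\psi_{n+1}$ and \eqref{omega} give
\[
[\psi_{n+1}-\omega_{n+1}t]_{n+1,z}\le Cr/M+2\beta<r ,
\]
so $\psi_{n+1}\in\cD_{n+1}(z)$.

By \eqref{exact2}, $\varphi-\cT_{\psi_{n+1}}\varphi=\varphi_n-f_n[\psi_n]$. Let $e_n$ bound the modulus of this difference. Applying Proposition~\ref{prop:step}(1) $J$ times gives
\[
|\varphi-\cT^J_{\psi_{n+1}}0|\le2e_n+M^{-J}.
\]
Convolve with $k_{n+1}*k_n$ and use Proposition~\ref{prop:step}(2), which applies on $\mathcal G$. We get $|\varphi_{n+1}-f_{n+1}[\psi_{n+1}]|\le C(e_n+e^{-R})$, which completes the induction.
\end{proof}

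\subsection{End of the proof}
On $[t_0,T_0\wedge\tau]$ we have $|\cL\psi-\omega_\delta|\le C\eta r$. By the maximum principle, $\Theta$ increases by at most $CR^2M^2\eta r$ on this interval.

Let $\Theta_n(t)=\sup_x|\psi_n-\theta_0-\omega_\delta t|$. For $T_n\le t\le\tau$, equation \eqref{exact1}, Lemma~\ref{lem:follow} and \eqref{omega} give
\[
|\cL\psi_n-\omega_\delta|\le C\eta r\ell_n^{-2}.
\]
By the maximum principle, $\Theta_n$ increases by at most $CR^2M^2\eta r$ on $[T_n,T_{n+1}\wedge\tau]$. At time $T_{n+1}$ we pass from $\Theta_n$ to $\Theta_{n+1}$ by \eqref{jump}. Summing over the scales and returning to $\psi$ by \eqref{follow}, we find
\[
\Theta(t)\le\Theta(t_0)+Cn_*R^2M^2\eta r\le2rM^{-3}\qquad(t_0\le t\le\tau).
\]
Duhamel's formula with the kernel $e^{tA}p_t$ gives $|a|+|\nabla a|\le C(\Lambda(t_0)+r^2)$. Duhamel's formula for $\psi$ on $[\max(t_0,t-1),t]$ gives $|\nabla\psi|\le C(rM^{-3}+r^2)$. Hence $\Lambda\le CrM^{-3}<r/M$ on $[t_0,\tau]$, and therefore $\tau=T$.

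It follows that $|Y-\gamma(\theta_0+\omega_\delta t)|\le CM^{-13}$ on $[t_0,T]$. Together with Lemma~\ref{lem:transient}, \eqref{choice} and \eqref{omega}, this yields, on $\mathcal G$,
\[
|X-U-y(\omega_\delta t)|\le CM^{-13}\qquad\text{at all sites, for }1\le t\le T .
\]

Finally, couple the torus with $\Z^d$ by using the same initial values and noises in a fundamental domain centred at $0$. For $|i|\le L/8$ the two fields $U$ agree. Apply \eqref{local} with $\ell=\lfloor L/4\rfloor$ up to the original time $T/\delta\le M^{3n_*}$. The expected supremum of the difference of the two solutions at such a site is at most $e^{-L/8}$. Markov's inequality and a union bound transfer the estimate to $\Z^d$. Since $M$ and $R$ are fixed powers of $1/\delta$, Theorem~\ref{th1} follows for small $c$. \qed

\section{Proof of Theorem \ref{th2}}\label{sec:proof2}

We return to the original variables. As in \cite{MS}, the process $e^{-\delta t\Omega}X$ solves \eqref{model} with $\Omega=0$ and rotated Brownian motions. It is thus enough to find a translation invariant stationary law $\nu$ of this gradient system with $\Omega\int x_0\dd\nu\ne0$. We combine the infrared bound with a variational estimate, an idea used for mean-field bounds in \cite{BC}.

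On the torus of even side $L$, with $n=L^d$ sites, the gradient system is reversible for
\[
\mu_L(\mathrm dx)\propto\exp\Big(-\frac{K}{2\sigma^2}\langle x,(1-P)x\rangle-\frac{\delta}{\sigma^2}\sum_i\Psi(x_i)\Big)\dd x .
\]
Write $x_i=\bar x+\tilde x_i$, where $\bar x$ is the spatial average. Let $\pi_L$ be the centred Gaussian law on fields of zero average with covariance $\varpi(1-P)^{-1}$ in each component, where $\varpi=\sigma^2/K$. Its one-site covariance tends to $\Gamma$ as $L\to\infty$. We use two known inequalities.
\begin{itemize}
\item \emph{The infrared bound} \cite{FSS}. Under $\mu_L$, the unitary Fourier coefficients of $x$ satisfy $\E|\hat x(\xi)|^2\le q\varpi/(1-\hat P(\xi))$ for $\xi\neq0$.
\item \emph{Talagrand's inequality} \cite{Ta}. If $\tilde x$ has relative entropy $h$ with respect to $\pi_L$, it can be coupled with $u\sim\pi_L$ so that $\E\langle\tilde x-u,(1-P)(\tilde x-u)\rangle\le2\varpi h$.
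\end{itemize}

\subsection{The field is nearly Gaussian}
Let
\[
\mathcal Z=\int\dd\bar x\int\pi_L(\mathrm d\tilde x)\exp\Big(-\delta\sigma^{-2}\sum_i\Psi(\bar x+\tilde x_i)\Big).
\]
Restrict $\bar x$ to a small ball around a minimizer of $\bar\Psi$ and apply Jensen's inequality in $\tilde x$. This gives $\log\mathcal Z\ge-\delta\sigma^{-2}n(\min\bar\Psi+o(1))$ as $L\to\infty$.

Let $\rho$ be the density of $\bar x$ under $\mu_L$. Let $h_L$ be the mean relative entropy, with respect to $\pi_L$, of the law of $\tilde x$ given $\bar x$. Then
\[
\log\mathcal Z=-\delta\sigma^{-2}n\,\E\Psi(x_0)-\int\rho\log\rho-h_L .
\]
Also $-\int\rho\log\rho\le\E|\bar x|^2+C\le C(1+|\E\Psi(x_0)|)$. Comparing the two expressions,
\begin{equation}\label{variational}
\E\Psi(x_0)+\frac{\sigma^2h_L}{\delta n}\le\min\bar\Psi+o(1).
\end{equation}
In particular $\E|x_0|^2\le C$ and $h_L\le C\delta n$ for large $L$.

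Apply Talagrand's inequality conditionally on $\bar x$. We obtain $u\sim\pi_L$, independent of $\bar x$, with $\E\langle\tilde x-u,(1-P)(\tilde x-u)\rangle\le C\delta n$. Use this for the modes with $1-\hat P\ge\sqrt\delta$, and the infrared bound for the others. Since $d\ge3$,
\begin{equation}\label{nearG}
\limsup_{L\to\infty}\frac1n\sum_i\E|\tilde x_i-u_i|^2\le C\delta^{1/2}+C\delta^{(d-2)/4}.
\end{equation}

\subsection{The average is away from the axis}
For $S>0$ the function $\Psi\wedge S$ is Lipschitz. Let $\bar\Psi_S$ be its Gaussian average. By \eqref{variational} and \eqref{nearG},
\[
\limsup_{\delta\to0}\limsup_{L\to\infty}\E\bar\Psi_S(\bar x)\le\min\bar\Psi .
\]
By assumption there is $b>0$ such that $\bar\Psi\ge\min\bar\Psi+4b$ on $\{|\Omega y|\le b\}$. As $S\to\infty$, $\bar\Psi_S$ increases to $\bar\Psi$ locally uniformly, and $\bar\Psi_S(y)\to S$ as $|y|\to\infty$. So for large $S$ we have $\bar\Psi_S\ge\min\bar\Psi-b$ everywhere, and $\bar\Psi_S\ge\min\bar\Psi+3b$ on $\{|\Omega y|\le b\}$. It follows that
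\[
\mu_L(|\Omega\bar x|>b)\ge1/2
\]
for small $\delta$ and large $L$.

\subsection{Breaking the symmetry}
Rotation invariance of $\mu_L$ gives $\E\,\Omega\bar x=0$. Along a subsequence, some fixed coordinate $\mathsf m$ of $\Omega\bar x$ satisfies $\E[\mathsf m\tanh\mathsf m]\ge c$. Let $\nu_L$ have density proportional to $2+\tanh\mathsf m$ with respect to $\mu_L$. It is translation invariant, has bounded second moments, and $|\Omega\int x_0\dd\nu_L|\ge c/3$.

For a stationary reversible diffusion, the mean square increment of an observable over time $t$ is at most $2t$ times its Dirichlet form. Under $\mu_L$ this gives $\E|\bar x(t)-\bar x(0)|^2\le2q\sigma^2t/n$. So the density can be evaluated at time $t$ instead of time $0$, at a cost $C\sqrt{t/n}$. The law at time $t$ of the gradient system started from $\nu_L$ is therefore within $C\sqrt{t/n}$ of $\nu_L$ in total variation.

Let $\nu$ be a weak limit point of the $\nu_L$, extended periodically to $\Z^d$. By uniform integrability, $\Omega\int x_0\dd\nu\ne0$. By Skorokhod's representation and \eqref{local}, the solutions on the tori started from $\nu_L$ converge in law, locally, to the solution on $\Z^d$ started from $\nu$. Hence $\nu$ is stationary for the gradient system, which proves Theorem~\ref{th2}. \qed

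\end{document}
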